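\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\wass}{\mathcal W}
\newcommand{\tT}{\widetilde T}
\newcommand{\eps}{\varepsilon}
\newcommand{\He}{\mathrm{He}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A Brownian--coboundary decomposition]{Birkhoff sums of nonuniformly hyperbolic maps are Brownian motion plus a coboundary}
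\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every mean zero $\R^d$-valued H\"older observable of a map modelled by a Young tower with return time in $L^p$, $p>2$, is cohomologous in an extension to an iid Gaussian sequence. Thus the error in the invariance principle need not grow with time. The covariance is a complete invariant for this notion of cohomology. For $p>3$, the transfer function can be chosen integrable if and only if the third cumulant vanishes. It can then be chosen with all moments below the sharp exponent $p-2$, and with an exponential moment if the tower has exponential tails. In particular, the finite horizon Lorentz gas is a Brownian motion plus a stationary process with exponential tails. The same method gives the Wasserstein rate $O(n^{1/p-1/2+\eps})$ in the multivariate weak invariance principle.
\end{abstract}
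\maketitle

\section{Introduction}
Consider an ergodic probability preserving map $T:(M,\mu)\to(M,\mu)$ and a mean zero observable $v:M\to\R^d$, with Birkhoff sums $S_n=\sum_{i<n}v\circ T^i$. The \emph{weak invariance principle} (WIP) asserts that the processes $W_n(t)=n^{-1/2}S_{[nt]}$, $t\in[0,1]$, converge in law to a Brownian motion $W$. It holds when $v$ is H\"older and $T$ is modelled by a Young tower \cite{Y98,Y99} with return time in $L^p$, $p\ge2$. We ask how close to a Brownian motion the Birkhoff sums really are.

One line of work measures the distance between the laws of $W_n$ and $W$. Rates for $d=1$ were found in \cite{AM,LW,DMR}, and for $d\ge1$ by Paviato \cite{Pav} and Fleming-V\'azquez \cite{FV}. The last paper, which is our starting point, covers invertible maps without exponential contraction along stable leaves. None of these rates is better than $n^{-1/4}$, and passing this threshold in the Wasserstein metric is described as an open problem in \cite{FW}.

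A second line of work seeks a Brownian motion $B$ such that $S_n-B_n$ grows slowly almost surely. Vector-valued results of this kind are due to Melbourne \& Nicol \cite{MN} and Gou\"ezel \cite{Gou}, and Korepanov \cite{Kor} obtained the error $o(n^\eps)$ for towers with exponential tails. For $d=1$, Cuny, Dedecker, Korepanov \& Merlev\`ede \cite{CDKM1,CDKM2} reached $n^{1/p}$, up to at most a logarithmic factor, by adapting \cite{BLW}. For iid non-Gaussian summands with exponential moments, the best possible error is $O(\log n)$ \cite{KMT,Bar}.

All of these are estimates with an error that tends to infinity. In this paper we prove an identity. For every $p>2$ and every $d$, there is a probability preserving extension $\tT$ of $T$ on which
\begin{equation}\label{eq:intro}
S_n=B_n+\chi\circ\tT^n-\chi\qquad\text{for all }n\ge0,
\end{equation}
where $B$ is a Brownian motion and $\chi$ is measurable (Theorem~\ref{thm:main}). This has the form of Gordin's martingale--coboundary decomposition \cite{Gor,KKM}, but the martingale is now exactly Brownian. In particular, $S_n-B_n$ is bounded in probability. There is no conflict with the lower bounds just mentioned, which concern the running maximum of the stationary sequence $\chi\circ\tT^n$.

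We also determine the critical moment of $\chi$, and this leads to a classification (Theorem~\ref{thm:class}). Two observables, over possibly different maps, are cohomologous in an extension exactly when their covariances agree. For $p>3$, they are integrably cohomologous exactly when their third cumulants agree as well. Higher cumulants play no role. As a by-product we obtain the rate $O(n^{1/p-1/2+\eps})$ in the multivariate WIP (Theorem~\ref{thm:rates}).

The closest precedents for \eqref{eq:intro} that we know come from other areas. Aaronson \& Keane \cite{AK} showed that large classes of recurrent lattice random walks are isomorphic as infinite measure preserving transformations. Invariant matchings of two planar Poisson processes exist, but the matching distance cannot be integrable \cite{HPPS}; we find the same behaviour when the third cumulant is nonzero.

The proof is a pathwise form of Lindeberg's replacement method. We begin with a Brownian path and replace it, one return to the base of the tower at a time, by an orbit. At each step the \emph{entire} remaining Brownian future is recoupled. A bounded auxiliary noise makes the moments before and after the step agree exactly. The effect of the step at a time $t$ units later is then summable in $t$, so the total effect at any given time is of order one. We use two couplings of the future. One is the maximal coupling \cite{Gol}. The other identifies two innovation processes, an idea related to stochastic localisation and to the martingale embeddings of \cite{EMZ}.

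Here is what the results say in some standard examples.

\begin{example}[Lorentz gas]\label{ex:lorentz}
Let $Q_n\in\R^2$ be the position at the $n$th collision in a periodic Lorentz gas with finite horizon. The collision map on the torus is modelled by a tower with exponential tails \cite{Y98}. The cell-change function $v$ is constant on the partition elements of the tower, so we may add $|v(x)-v(y)|$ to the metric and regard $v$ as Lipschitz. By time reversal, $S_n$ and $-S_n$ have the same law, so the third cumulant vanishes. Hence $Q_n-Q_0=B_n+\chi_n-\chi_0$, where $(\chi_n)$ is stationary and has an exponential moment.
\end{example}

\begin{example}[Intermittent maps]
For the Liverani--Saussol--Vaienti map and the intermittent baker's map with parameter $\alpha\in(0,\frac12)$, any $p<1/\alpha$ is allowed; see \cite{FV}. So \eqref{eq:intro} holds throughout this range of $\alpha$, with $\chi\in L^r$ for $r<\min\{1,1/\alpha-2\}$. The Wasserstein rate is $O(n^{\alpha-1/2+\eps})$ for every $d$.
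\end{example}

\begin{example}[Bunimovich flowers]
Here any $p<3$ is allowed \cite{CZ}. We obtain \eqref{eq:intro} with $\chi\in L^r$ for all $r<1$. The Wasserstein-$1$ rate $O(n^{-3/34})$ of \cite{FV} improves to $O(n^{-1/6+\eps})$.
\end{example}

\begin{notation}
We write $a\ll b$ for $a\le Cb$. The constants $C,c>0$ may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_r$ for the $L^r$ norm and $t_+=\max\{t,0\}$. From now on $\alpha$ denotes a multi-index.
\end{notation}

Section~\ref{sec:setup} contains the statements. In Section~\ref{sec:prelim} we construct the two couplings and prepare the dynamical system. The theorems are proved in Section~\ref{sec:proof}.

\section{Setup and main results}\label{sec:setup}
\subsection{Nonuniformly hyperbolic maps}
Let $M$ be a bounded metric space. We say that $T$ is \emph{nonuniformly hyperbolic of order $p$} if it is modelled by a Young tower, in the sense of \cite[Section~2.1]{CDKM2}, whose return time lies in $L^p$. It has \emph{exponential tails} if the return time has an exponential moment. Neither mixing nor exponential contraction along stable leaves is required. The only property we use is the following, which is \cite[Theorem~2.4]{CDKM2} and builds on \cite{Kor}.

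\begin{prop}\label{prop:tower}
There are a countable probability space $\mathcal A$ of \emph{letters} and a height function $h:\mathcal A\to\{1,2,\dots\}$ in $L^p$ such that $T$ is a factor of the tower map on
\[\Delta=\{(a,j):a\in\mathcal A^\Z,\ 0\le j<h(a_0)\}\]
over the Bernoulli shift. Every H\"older observable lifts to a bounded function $v$ on $\Delta$ such that, for some $\theta\in(0,1)$,
\begin{equation}\label{eq:holder}
|v(a,j)-v(a',j)|\ll\theta^n\quad\text{whenever }a_i=a'_i\text{ for all }|i|\le n.
\end{equation}
If $T$ has exponential tails, then $h$ has an exponential moment.
\end{prop}

Throughout, $T$ is nonuniformly hyperbolic of order $p>2$, and $v:M\to\R^d$ is H\"older with mean zero. The covariance and, when $p>3$, the third cumulant are
\[\Sigma=\lim_{n\to\infty}\frac1n\int S_n^{\otimes2}\,d\mu,\qquad\kappa=\lim_{n\to\infty}\frac1n\int S_n^{\otimes3}\,d\mu.\]
These limits exist by Lemma~\ref{lem:cumulants}. We write $\kappa(z)=\langle\kappa,z^{\otimes3}\rangle$.

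\subsection{The Brownian--coboundary decomposition}
Our main result is the following.

\begin{theorem}\label{thm:main}
There are an invertible probability preserving system $(\widetilde M,\widetilde\mu,\tT)$, a factor map $\pi:\widetilde M\to M$ and measurable functions $Z,\chi:\widetilde M\to\R^d$ such that
\begin{equation}\label{eq:main}
v\circ\pi=Z+\chi\circ\tT-\chi,\qquad (Z\circ\tT^n)_{n\in\Z}\text{ is iid with law }N(0,\Sigma).
\end{equation}
The decomposition can be chosen as follows.
\begin{enumerate}
\item For every $q<\min\{p,3\}$ there is $C>0$ such that
\begin{equation}\label{eq:tail}
\widetilde\mu\Big(\max_{0\le k\le n}|\chi\circ\tT^k|>y\Big)\le C(n+y^2)y^{-q}\qquad\text{for all }n\ge0,\ y\ge1.
\end{equation}
In particular, $\chi\in L^r$ for $0<r<\min\{p-2,1\}$.
\item If $p>3$ and $\kappa=0$, then \eqref{eq:tail} holds for every $q<p$. In particular, $\chi\in L^r$ for $r<p-2$.
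\item If $T$ has exponential tails and $\kappa=0$, then $e^{c|\chi|}\in L^1$ for some $c>0$.
\end{enumerate}
\end{theorem}

Interpolating the sums of $Z$ by independent Brownian bridges gives \eqref{eq:intro}. An extension is needed whenever $\Sigma\ne0$ and $T$ has finite entropy, since an iid Gaussian sequence has infinite entropy. The critical exponents in Theorem~\ref{thm:main} cannot be improved:

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item If $p>3$ and $\kappa\ne0$, then $\chi\notin L^1$ in every decomposition \eqref{eq:main}.
\item For each $\beta>2$ there are a map of every order $p<\beta$ and a H\"older observable such that, in every decomposition \eqref{eq:main}, $\chi\notin L^r$ for all $r>\beta-2$.
\item If $\Sigma\ne0$, then in every decomposition \eqref{eq:main} we have $e^{C|\chi|}\notin L^1$ for large $C$.
\end{enumerate}
\end{prop}

\begin{defn}
Observables $v,v'$ over probability preserving maps $T,T'$ are \emph{cohomologous in an extension} if $T$ and $T'$ have a common probability preserving extension $\tT$ on which $v-v'=\chi\circ\tT-\chi$ for some measurable $\chi$. They are \emph{integrably} so if we can take $\chi\in L^1$.
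\end{defn}

\begin{theorem}\label{thm:class}
Let $T,T'$ be nonuniformly hyperbolic of order $p>2$. Let $v,v'$ be mean zero $\R^d$-valued H\"older observables over them.
\begin{enumerate}
\item They are cohomologous in an extension if and only if $\Sigma=\Sigma'$.
\item If $p>3$, they are integrably cohomologous in an extension if and only if $\Sigma=\Sigma'$ and $\kappa=\kappa'$.
\end{enumerate}
\end{theorem}

\begin{remark}
Recurrence of a cocycle is invariant under cohomology and under passing to extensions \cite{Sch}. So Theorem~\ref{thm:main} shows that $\liminf_n|S_n|=0$ almost surely if and only if $\Sigma$ has rank at most two. This illustrates the kind of local information that an approximation with growing error does not transfer.
\end{remark}

\subsection{Rates in the WIP}
Let $\wass_r(W_n,W)$ be the infimum of $\|\sup_{t}|W_n(t)-W(t)|\|_r$ over all couplings of $W_n$ with a Brownian motion $W$ of covariance $\Sigma$.

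\begin{theorem}\label{thm:rates}
\begin{enumerate}
\item For all $1\le r<p$ and $\eps>0$, we have $\wass_r(W_n,W)\ll n^{1/p-1/2+\eps}$. There is also a coupling with a Brownian motion $B$ such that $S_n-B_n=o(n^{1/p+\eps})$ almost surely for all $\eps>0$.
\item If $p>3$, $\kappa=0$ and $1\le r<p-2$, then there are couplings such that
\[\sup_{0\le t\le1}\|W_n(t)-W(t)\|_r\ll n^{-1/2}.\]
\item If $T$ has exponential tails and $\kappa=0$, then $\wass_r(W_n,W)\ll n^{-1/2}\log n$ for all $r<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the Wasserstein-$r$ distance for the norm of $L^r[0,1]$ is $O(n^{-1/2})$. This is optimal when $\Sigma\ne0$, because $W_n$ is a step function. For $d=1$, the almost sure bound in (i) is slightly weaker than that of \cite{CDKM2}. Our proofs use the tower, whereas \cite{FV} assumes only a functional correlation bound. We do not treat the endpoint $p=2$.
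\end{remark}

\section{Preliminaries}\label{sec:prelim}
\subsection{Probabilistic preliminaries}\label{sec:prob}
Let $L$ be a mean zero L\'evy process in $\R^d$ with nondegenerate Gaussian part and a finite, compactly supported L\'evy measure. Write $\E e^{z\cdot L_1}=e^{\Lambda_L(z)}$. Except in the proof of Theorem~\ref{thm:class}(ii), $L$ will be a standard Brownian motion.

Fix $K\ge1$. An \emph{initial condition} is a random pair $(\tau,A)\in\Z_{\ge0}\times\R^d$ such that, with $H=1+\tau$,
\[|A|\le KH,\qquad\E H^p\le K.\]
In the \emph{exponential case} we also require $\E e^{H/K}\le K$. Taking $L$ independent of $(\tau,A)$, we set
\[Y_t=A+L_{(t-\tau)_+}.\]
Define coefficients $c_\alpha$ by $e^{z\cdot A-\tau\Lambda_L(z)}=\sum_\alpha c_\alpha z^\alpha$. Then $|c_\alpha|\ll H^{|\alpha|}$, so $m_\alpha=\E c_\alpha$ is defined for $|\alpha|<p$. Let $\nu<p$ be an integer. Two initial conditions \emph{agree to order $\nu$} if $m_\alpha=m'_\alpha$ for $|\alpha|\le\nu$. Here and below, primes refer to the second initial condition. Constants in this subsection depend only on $K$, $p$ and the law of $L$.

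\begin{lemma}\label{lem:expansion}
Let $f_t$ be the density of $L_t/\sqrt t$, and let $g_t$ be the density of the measure $\PP(Y_t/\sqrt t\in\cdot\,,\ H\le\sqrt t)$. For large $t$, in every Schwartz seminorm, $f_t=O(1)$ and
\[g_t=\sum_{|\alpha|<p}m_\alpha t^{-|\alpha|/2}(-\partial)^\alpha f_t+O(t^{-p/2}).\]
\end{lemma}
\begin{proof}
Put $\eps=t^{-1/2}$ and condition on a value of $(\tau,A)$ with $\eps H\le1$. For $0\le\lambda\le\eps$ let
\[\Psi_\lambda(\xi)=\exp\big\{t\Lambda_L(i\eps\xi)+i\lambda\xi\cdot A-\tau\Lambda_L(i\lambda\xi)\big\}.\]
Then $\Psi_0$ and $\Psi_\eps$ are the characteristic functions of $L_t/\sqrt t$ and $Y_t/\sqrt t$. We have $\operatorname{Re}t\Lambda_L(i\eps\xi)\le-c|\xi|^2$ and $|\tau\Lambda_L(i\lambda\xi)|\ll\eps|\xi|^2$. Hence $|\Psi_\lambda(\xi)|\le e^{-c|\xi|^2/2}$ for large $t$.

The derivatives of $\Lambda_L$ of order at least two are bounded on $i\R^d$, and $\nabla\Lambda_L(0)=0$. So the $\xi$-derivatives of the exponent are bounded by fixed polynomials in $|\xi|$, and the derivatives involving $\lambda$ are bounded by $H$ times such polynomials. Thus $\partial_\lambda^j\Psi_\lambda=O(H^j)$ in every Schwartz seminorm. Taylor's formula in $\lambda$ gives
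\[\Psi_\eps(\xi)=\Psi_0(\xi)\sum_{|\alpha|<p}c_\alpha(i\eps\xi)^\alpha+O\big((\eps H)^p\big).\]
Integrate over $\{\eps H\le1\}$, note that $\eps^{|\alpha|}\E[|c_\alpha|;\eps H>1]\ll\eps^p$, and invert the Fourier transform.
\end{proof}

Our first coupling makes the two processes coalesce.

\begin{lemma}\label{lem:exact}
Suppose that two initial conditions agree to order $\nu$. Then $(\tau,A,L)$ and $(\tau',A',L')$ can be coupled so that $Y_t=Y'_t$ for all integers $t\ge\cT$, where
\[\PP(\cT>m)\ll m^{-\min\{p,\nu+1\}/2}\qquad\text{for all }m\ge1.\]
\end{lemma}
\begin{proof}
By Goldstein's theorem \cite{Gol}, any two random sequences in $\R^d$ have a coupling with the following property, simultaneously for all $m$: the probability that they differ at some time $t\ge m$ equals the total variation distance between the laws of $(Y_t)_{t\ge m}$ and $(Y'_t)_{t\ge m}$.

On $\{H\le\sqrt m\}$, the process $Y_{m+t}-Y_m$ is a copy of $L$ independent of $Y_m$. So this distance is at most
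\[\|g_m-g'_m\|_{L^1(\R^d)}+\PP(H>\sqrt m)+\PP(H'>\sqrt m).\]
Now apply Lemma~\ref{lem:expansion}. The remaining variables are added using regular conditional distributions.
\end{proof}

In the second coupling the processes need not meet, but their difference has better tails.

\begin{lemma}\label{lem:smooth}
Let $L$ be a standard Brownian motion, and suppose that two initial conditions agree to order $\nu\ge2$. Put $\cT=2\max\{\tau,\tau'\}$. There are a coupling and nonnegative random variables $G_m,E_m$, nonincreasing in $m$, such that for all large $m$,
\begin{equation}\label{eq:GE}
|Y_t-Y'_t|\le G_m+E_m\quad\text{for all }t\ge m,\text{ on the event }\{\cT\le m\}.
\end{equation}
Moreover, $\|G_m\|_b\le C(b/m)^{\nu/2}$ for all $b\ge1$, and $\E E_m\ll m^{-(p-1)/2}$. In the exponential case we can arrange that $\E E_m\ll e^{-cm}$.
\end{lemma}
\begin{proof}
\emph{Step 1: the coupling.} Given $(\tau,A)$, the process $u\mapsto uY_{1/u}$ is a Brownian bridge from $0$ to $A/\tau$ on $[0,1/\tau]$. If $\tau=0$, it is a Brownian motion with drift $A$. Let $(X_u)_{0\le u\le1}$ follow this process while $\tau u\le\frac12$, and then continue with independent Brownian increments. Given $(\tau,A)$, the process $X$ is a diffusion with unit diffusion matrix and drift
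\[\beta_u=\frac{A-\tau X_u}{1-\tau u}\,1_{\{\tau u\le1/2\}},\qquad\E\big[|\beta_u|^2\mid\tau,A\big]\ll H^2.\]
Let $b_u$ be a progressively measurable version of $\E[\beta_u\mid X_s,\,s\le u]$. The innovation process $I_u=X_u-\int_0^ub_s\,ds$ is a martingale in the filtration of $X$. By L\'evy's characterisation it is a standard Brownian motion (see \cite[Chapter~7]{LS}).

Do the same for the second initial condition. Couple the two constructions by setting $I=I'$ and making them conditionally independent given $I$. Then
\begin{equation}\label{eq:diff}
X_u-X'_u=\int_0^u(b_s-b'_s)\,ds.
\end{equation}

\emph{Step 2: the likelihood.} If $\tau u\le\frac12$, the conditional law of $(X_s)_{s\le u}$ has density $\ell_u(X_u)$ with respect to Wiener measure, where
\[\ell_u(y)=(1-\tau u)^{-d/2}\exp\Big\{\frac{2y\cdot A-u|A|^2-\tau|y|^2}{2(1-\tau u)}\Big\}.\]
Note that $\beta_u=\nabla\log\ell_u(X_u)$. Let $\varphi_u$ be the density of $N(0,u\,\mathrm{Id})$, and define Hermite polynomials by $\He_\alpha(u,\cdot)\varphi_u=(-u\partial)^\alpha\varphi_u$. The polynomial $\He_\alpha(u,y)$ is homogeneous of degree $|\alpha|$ in $(\sqrt u,y)$. Both $\ell$ and $\He_\alpha$ solve the backward heat equation. Comparing them at $u=0$ shows that the Taylor series of $\ell$ at the origin is $\sum c_\alpha\He_\alpha$.

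Put $F_u(y)=\E[\ell_u(y);\Omega_u]$, where $\Omega_u$, an approximation $P_u$ of $F_u$, and an error size $\varrho(u)$ are given by
\[\begin{array}{llll}
\text{in general:}&\Omega_u=\{H\le u^{-1/2}\},&P_u=\sum_{|\alpha|<p}m_\alpha\He_\alpha(u,\cdot),&\varrho(u)=u^{(p-1)/2};\\[3pt]
\text{exponential case:}&\Omega_u=\{2uH\le1\},&P_u=F_u,&\varrho(u)=e^{-c/u}.
\end{array}\]
We claim that there are $\delta,u_0>0$ such that, for $u\le u_0$ and $|y|\le2\delta$,
\begin{gather}
P_u\ge\tfrac12,\qquad|P_u|+|\nabla P_u|+|\nabla^2P_u|\ll1,\label{eq:P1}\\
|P_u-P'_u|+|\nabla P_u-\nabla P'_u|\ll(|y|+\sqrt u)^\nu,\label{eq:P2}
\end{gather}
and moreover
\begin{equation}\label{eq:P3}
\E[H;\Omega_u^c]+\int_{\R^d}\Big(|F_u-P_u|+|\nabla F_u-\nabla P_u|+|\nabla P_u|1_{\{|y|>\delta\}}\Big)\varphi_u\,dy\ll\varrho(u).
\end{equation}

In the general case, \eqref{eq:P1} and \eqref{eq:P2} hold because $m_0=1$, the $m_\alpha$ are bounded, and $m_\alpha=m'_\alpha$ for $|\alpha|\le\nu$. The remainder in Lemma~\ref{lem:expansion} at $t=1/u$ is exactly $(F_u-P_u)(\sqrt u\,y)\varphi_1(y)$. So the first two terms of the integral in \eqref{eq:P3} contribute $O(u^{p/2})$ and $O(u^{(p-1)/2})$. The third is a Gaussian tail, and $\E[H;\Omega_u^c]\ll u^{(p-1)/2}$.

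Consider the exponential case. On $\Omega_u$, for $s\le u$ and $|y|\le2\delta$, the derivatives of order $j$ of $(s,y)\mapsto\ell_s(y)$ are $O(H^{2j}e^{4K\delta H})$. This is integrable when $\delta$ is small. Also $\E[|c_\alpha|;\Omega_u^c]\ll e^{-c/u}$. By Taylor's formula, $F_u-\sum_{|\alpha|\le\nu}m_\alpha\He_\alpha$ and its gradient are $O((|y|+\sqrt u)^\nu)$. This gives \eqref{eq:P1} and \eqref{eq:P2} after decreasing $\delta$ and $u_0$. The integral in \eqref{eq:P3} is at most $\E[|\beta_u|;\Omega_u,|X_u|>\delta]$. On $\Omega_u$, the vector $X_u$ is conditionally Gaussian with mean $uA$ and covariance at most $u\,\mathrm{Id}$, so this expectation is $O(e^{-c/u})$. The claim follows.

\emph{Step 3: the drift.} Choose a smooth $\eta:\R^d\to[0,1]$ that equals $1$ on $\{|y|\le\delta\}$ and vanishes outside $\{|y|<2\delta\}$. Put $\bar b_u=\eta\nabla P_u/P_u$. By \eqref{eq:P1} and \eqref{eq:P2}, the functions $\bar b_u,\bar b'_u$ are uniformly bounded and Lipschitz, and
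\begin{equation}\label{eq:bb}
|\bar b_u(y)-\bar b'_u(y)|\ll(|y|+\sqrt u)^\nu\qquad\text{for all }y\in\R^d.
\end{equation}
On paths up to time $u$, the vector measure $\Gamma\mapsto\E[\beta_u-\bar b_u(X_u);\Omega_u,X\in\Gamma]$ has density $(\nabla F_u-\bar b_uF_u)(X_u)$ with respect to Wiener measure. Moreover,
\[\nabla F_u-\bar b_uF_u=\nabla(F_u-P_u)-\bar b_u(F_u-P_u)+(1-\eta)\nabla P_u.\]
Hence by \eqref{eq:P3},
\[\E|b_u-\bar b_u(X_u)|\le\E\big[|\beta_u|+C;\Omega_u^c\big]+\int|\nabla F_u-\bar b_uF_u|\varphi_u\,dy\ll\varrho(u).\]

\emph{Step 4: conclusion.} Let $e_s=|b_s-\bar b_s(X_s)|+|b'_s-\bar b'_s(X'_s)|$. The point $I_s+\int_0^s\bar b_{s'}(X_{s'})\,ds'$ has norm at most $|I_s|+Cs$ and lies within $\int_0^se$ of $X_s$. Applying \eqref{eq:bb} at this point and using the Lipschitz bounds, we get
\[|b_s-b'_s|\ll|X_s-X'_s|+(|I_s|+\sqrt s)^\nu+e_s+\int_0^se_{s'}\,ds'.\]
By \eqref{eq:diff} and Gronwall's inequality,
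\[|X_u-X'_u|\ll\int_0^u\big((|I_s|+\sqrt s)^\nu+e_s\big)\,ds\qquad\text{for }u\le u_0.\]
For $t\ge\max\{\cT,1\}$ we have $Y_t-Y'_t=t(X_{1/t}-X'_{1/t})$. So \eqref{eq:GE} holds with
\[G_m=C\sup_{s\le1/m}(|I_s|+\sqrt s)^\nu,\qquad E_m=C\int_0^{1/m}\frac{e_s}{s}\,ds.\]
The moment bounds follow from Brownian scaling and $\E e_s\ll\varrho(s)$.
\end{proof}

\subsection{Consequences of the tower structure}\label{sec:tower}
The sum of $v$ over a tall column of $\Delta$ can depend strongly on the letters that follow it. We remove this difficulty by grouping letters into words.

Choose $K_0$ such that $h^*=h1_{\{h>K_0\}}$ has mean less than $1$. Read iid letters $a_1,a_2,\dots$ until the first time $\sigma$ at which $\sum_{i\le\sigma}(h^*(a_i)-1)=-1$. Call $w=a_1\cdots a_\sigma$ a \emph{word}. Its height is
\[\tau(w)=\sum_{i\le\sigma}h(a_i)\le(K_0+1)\sigma.\]
For a random walk with negative drift, the first passage time below zero has a $p$th (respectively, exponential) moment if the positive part of the step does \cite[Section~3.3]{Gut}. So $\tau$ inherits these moments from $h$. The walk descends by at most one at each step, so
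\begin{equation}\label{eq:word}
\text{a letter followed by $e$ letters in its word has height at most $K_0+e$.}
\end{equation}

Discard words of probability zero, and let $f:\widehat\Delta\to\widehat\Delta$ be the tower of height $\tau$ over the two-sided Bernoulli shift on words. Concatenation maps $\widehat\Delta$ to $\Delta$ and commutes with the dynamics. It also preserves the measures. Indeed, $\sigma$ is a stopping time, so the letters of $w_0w_1\cdots$ are iid, and the forward averages of cylinder functions converge to their integrals on $\Delta$. We may therefore work on $\widehat\Delta$.

We call $x=(\dots,w_{-2},w_{-1})$ a \emph{past}, and write $xw$ for the past obtained by appending $w$. Let $\E_w$ denote the average over one word. Put $\vartheta=\theta^{1/3}$. Let $\cH$ be the Banach algebra of bounded functions of the past that vary by $O(\vartheta^n)$ when the last $n\ge0$ words are fixed. The operator $\cP\phi(x)=\E_w\phi(xw)$ contracts the corresponding seminorm by $\vartheta$. Hence $1-\cP$ is invertible on the mean zero functions in $\cH$.

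Along an orbit, let $0\le t_0<t_1<\cdots$ be the times of the visits to the base, which we call \emph{renewals}. Let $x_k$ be the past at time $t_k$, and let $\tau_k=t_{k+1}-t_k$. Write $\rho_s$ for the first renewal at or after time $s$. Under the invariant measure, $\rho_0\in L^{p-1}$.

The next lemma combines the arguments of Sinai \cite{Sin} and Gordin \cite{Gor}.

\begin{lemma}\label{lem:model}
There is a function $U(x,w)$ with $\|U(\cdot,w)\|_{\cH}\ll\tau(w)$ and $\E_wU(x,w)=0$ for every $x$, such that the following holds. Let $\hat v:\widehat\Delta\to\R^d$ equal $U(x,w_0)$ on the base and $0$ elsewhere. Then $v=\hat v+g\circ f-g$, where $|g|\ll1+\rho_0$.
\end{lemma}
\begin{proof}
For a past $x$ and a future $\omega=(w_0,w_1,\dots)$, let $v_i(x|\omega)$ be the value of $v\circ f^i$ at the corresponding point of the base. Fix a future $\omega^*$ and put
\[V(x|\omega)=\sum_{0\le i<\tau(w_0)}v_i(x|\omega),\qquad\Phi(x|\omega)=\sum_{i<0}\big(v_i(x|\omega)-v_i(x|\omega^*)\big).\]
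By \eqref{eq:holder} and \eqref{eq:word}, a letter followed by $e$ letters of $x$ contributes $O((K_0+e)\theta^e)$ to $\Phi$. So $\Phi$ is bounded. Now change $x$ while fixing its last $n\ge1$ words. Treating $e<n/2$ and $e\ge n/2$ separately, we see that $\Phi$ changes by $O(n^2\theta^{n/2})$. Also $V$ changes by $O(\tau(w_0)\theta^n)$. Therefore $U_0(x,w)=(V+\Phi)(x|w\omega^*)$ satisfies $\|U_0(\cdot,w)\|_\cH\ll\tau(w)$. Directly from the definitions,
\[V(x|w\omega)=U_0(x,w)+\Phi(xw|\omega)-\Phi(x|w\omega).\]
In particular, $U_0$ has mean zero. Solve $(1-\cP)\phi=\E_wU_0(\cdot,w)$ and set $U(x,w)=U_0(x,w)+\phi(xw)-\phi(x)$. Finally, let $g=\Phi-\phi$ on the base and $g=g\circ f^{\rho_0}-S_{\rho_0}$ elsewhere.
\end{proof}

Write $R_n=\sum_{i<n}\hat v\circ f^i$ and $\delta_n=S_n-R_n=g\circ f^n-g$. If $\rho_0\ge n$, then $R_n=0$. Hence
\begin{equation}\label{eq:delta}
\max_{i\le n}|\delta_i|\ll\min\{\rho_0,n\}+\max_{k<n}\tau_k,\qquad\text{so}\qquad\Big\|\max_{i\le n}|\delta_i|\Big\|_p\ll n^{1/p}.
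\end{equation}
Let $\cF_n$ be generated by the initial level and the words that start before time $n$. Then $R$ is an $(\cF_n)$-martingale whose increments have uniformly bounded conditional $p$th moments. This holds both under the invariant measure and under the law $\PP_x$ of an orbit started in the base with a given past $x$.

\begin{lemma}\label{lem:dev}
Let $b\ge p/2$. Under either law, for all $s\ge0$ and $m,y\ge1$,
\[\PP\Big(\max_{i\le m}|R_{s+i}-R_s|>y\Big)\ll my^{-p}+(m/y^2)^b.\]
If $T$ has exponential tails, the left side is at most $e^{-m}$ for $y\ge Cm$. Both bounds also hold for $L$ at integer times.
\end{lemma}
\begin{proof}
Split each increment according to whether its norm exceeds $y$, and centre both parts conditionally. The large parts have total $L^1$ norm $O(my^{1-p})$. By Burkholder's inequality \cite[Theorem~21.1]{Bur}, the maximal partial sum of the small parts has $2b$th moment $O(m^b+my^{2b-p})$. Markov's inequality gives the first bound. For exponential tails, $\E\exp(c\sum_{i<m}|R_{s+i+1}-R_{s+i}|)\le C^m$, which gives the second.
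\end{proof}

Fix $\nu\in\{2,3\}$ with $\nu<p$. We write $\equiv$ for equality of formal power series in $z$ up to and including degree $\nu$. Expectations of such series are taken coefficient by coefficient.

\begin{lemma}\label{lem:eigen}
There are polynomials $\Lambda(z)=\sum_{2\le|\alpha|\le\nu}\Lambda_\alpha z^\alpha$ and $\psi_z=1+\sum_{2\le|\alpha|\le\nu}\psi_\alpha z^\alpha$, with $\Lambda_\alpha\in\R$ and $\psi_\alpha\in\cH$, such that for every $x$,
\begin{equation}\label{eq:eigen}
\E_w\big[e^{z\cdot U(x,w)-\tau(w)\Lambda(z)}\psi_z(xw)\big]\equiv\psi_z(x).
\end{equation}
\end{lemma}
\begin{proof}
In degree one, \eqref{eq:eigen} says that $\E_wU=0$. For $|\alpha|\ge2$, the equation for the coefficient of $z^\alpha$ reads $(1-\cP)\psi_\alpha=\phi_\alpha-\Lambda_\alpha\E_w\tau$, where $\phi_\alpha$ is determined by the coefficients of lower degree. We have $\phi_\alpha\in\cH$ because $\E_w\tau^\nu<\infty$. Choose $\Lambda_\alpha$ so that the right side has mean zero, and solve for $\psi_\alpha$.
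\end{proof}

To identify $\Lambda$, we need a simple consequence of the ergodic theorem.

\begin{lemma}\label{lem:ergodic}
Let $\tT$ be any probability preserving map, and let $\chi\in L^a$ with $a\in\{1,2\}$. Suppose that $(F_n)$ is bounded in the dual of $L^a$ and that $\|F_n\circ\tT-F_n\|_1\to0$. Then $\E[F_n(\chi\circ\tT^n-\chi)]\to0$.

Consequently, if two real Birkhoff sums satisfy $S_n-S'_n=\chi\circ\tT^n-\chi$ with $\chi\in L^1$, then
\begin{equation}\label{eq:invariant}
\E\sin(S_n/\sqrt n)-\E\sin(S'_n/\sqrt n)=o(n^{-1/2}).
\end{equation}
\end{lemma}
\begin{proof}
The first claim is trivial for invariant $\chi$. If $\chi=\phi\circ\tT-\phi$ with $\phi$ bounded, it follows from $\E[F_n\,\chi\circ\tT^k]=\E[(F_n-F_n\circ\tT)\,\phi\circ\tT^{k+1}]$. Sums of such functions are dense in $L^a$ by the mean ergodic theorem.

For the second claim, put $d_n=\chi\circ\tT^n-\chi$. Then $\sqrt n$ times the left side of \eqref{eq:invariant} equals
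\[\E[d_n\cos(S_n/\sqrt n)]+O\big(\E\min\{|d_n|,d_n^2/\sqrt n\}\big).\]
The first term tends to zero by the first claim, and the second by uniform integrability.
\end{proof}

\begin{lemma}\label{lem:cumulants}
The limit $\Sigma$ exists and equals $\E[\hat v\otimes\hat v]$. The quadratic part of $\Lambda$ is $\frac12z\cdot\Sigma z$. If $p>3$ and $\nu=3$, then $\kappa$ exists, the cubic part of $\Lambda$ is $\frac16\kappa(z)$, and for $\xi\in\R^d$,
\begin{equation}\label{eq:edgeworth}
\lim_{n\to\infty}\sqrt n\,\E\sin(\xi\cdot S_n/\sqrt n)=-\tfrac16\kappa(\xi)\,e^{-\xi\cdot\Sigma\xi/2}.
\end{equation}
\end{lemma}
\begin{proof}
We work under the invariant measure. By considering $\xi\cdot v$, we may assume that $d=1$ and $\xi=1$. We have $\E R_n^2=n\E\hat v^2$, and $\|\delta_n\|_2=o(\sqrt n)$ by \eqref{eq:delta}. Integrating the degree two part of \eqref{eq:eigen} over $x$ gives $\Lambda_2=\frac12\E\hat v^2$. This proves the claims about $\Sigma$. Now let $p>3$.

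\emph{The third moment.} By \eqref{eq:eigen},
\[\tfrac16R_{t_k}^3-\Lambda_2(t_k-t_0)R_{t_k}+\psi_2(x_k)R_{t_k}-\Lambda_3(t_k-t_0)+\psi_3(x_k)\]
is a martingale in $k$. Stop it at the first $k$ with $t_k\ge n$; this index is at most $n$. At that moment $R_{t_k}=R_n$, and $t_k-t_0-n=\rho_0\circ f^n-\rho_0$ is bounded in $L^2$. Since $\E R_n=0$, we obtain $\E R_n^3=6\Lambda_3n+O(\sqrt n)$.

Lemma~\ref{lem:dev} and $g\in L^{p-1}$ give $\PP(|S_n|>y)\ll ny^{-p}+(n/y^2)^p$ for $1\le y\le Cn$. As $|S_n|\ll n$, it follows that $\|S_n\|_4\ll\sqrt n$. Also $\|\delta_n\|_2\ll1$, and $\|\delta_n\|_3^3=o(n)$ by \eqref{eq:delta}. Consider
\[\E S_n^3-\E R_n^3=3\E[S_n^2\delta_n]-3\E[S_n\delta_n^2]+\E\delta_n^3.\]
The first term is $o(n)$ by Lemma~\ref{lem:ergodic} with $F_n=S_n^2/n$. The second is bounded in absolute value by $3\|S_n\|_4\|\delta_n\|_2^{1/2}\|\delta_n\|_3^{3/2}=o(n)$. The third is $o(n)$ too. Hence $\kappa=6\Lambda_3$.

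\emph{Proof of \eqref{eq:edgeworth}.} Put $z=i/\sqrt n$ and
\[N_k=\exp\{zR_{t_k}+(n-t_k)_+\Lambda(z)\}\,\psi_z(x_k).\]
Note that $n\Lambda(z)$ is bounded. If $j=n-t_k\ge1$, then
\[\big|\E[N_{k+1}-N_k\mid\cF_{t_k}]\big|\ll\big|\E_w[e^{zU(x_k,w)-\min\{\tau,j\}\Lambda(z)}\psi_z(x_kw)]-\psi_z(x_k)\big|.\]
The integrand is bounded, and differs from its cubic Taylor polynomial in $z$ by $O((\tau/\sqrt n)^{\min\{p,4\}})$. Replacing $\min\{\tau,j\}$ by $\tau$ in that polynomial changes its mean by $O(n^{-1}\E_w[\tau^2;\tau>j])=O(n^{-1}j^{2-p})$. By \eqref{eq:eigen}, the right side is therefore $O(n^{-\min\{p,4\}/2}+n^{-1}j^{2-p})$.

Each $j\in[1,n]$ occurs at most once, so these errors sum to $o(n^{-1/2})$. Stop as before, and use $\psi_z=1+O(1/n)$ and $t_0\in L^1$. We obtain $\E e^{zR_n}=e^{n\Lambda(z)}+o(n^{-1/2})$. Taking imaginary parts proves \eqref{eq:edgeworth} for $R_n$. Since $g\in L^1$, it holds for $S_n$ by \eqref{eq:invariant}.
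\end{proof}

If $\xi\cdot\Sigma\xi=0$, then $\xi\cdot U=0$ almost everywhere, and hence everywhere by continuity. So $U$ takes values in the range of $\Sigma$. If $\Sigma=0$, then $R=0$ and no coupling is needed. Otherwise, when dealing with $R$, we restrict to this range and choose coordinates in which $\Sigma=\mathrm{Id}$.

The last lemma of this section realises $\psi_z$ by a bounded noise.

\begin{lemma}\label{lem:noise}
Suppose that $\Lambda_L\equiv\Lambda$. There are probability measures $\lambda_x$, supported in a fixed cube, with the following property. For any past $x$, let $\zeta$ have law $\lambda_x$, let $w$ be a random word, and given $w$ let $\zeta'$ have law $\lambda_{xw}$. Then
\[(0,\zeta)\qquad\text{and}\qquad\big(\tau(w),\,U(x,w)+\zeta'\big)\]
are initial conditions that agree to order $\nu$, with $K$ independent of $x$. If $T$ has exponential tails, they belong to the exponential case.
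\end{lemma}
\begin{proof}
Let $\zeta_0$ be uniform on $[-1,1]^d$. The Gram matrix of the monomials of degree at most $\nu$ is invertible. So there are polynomials $Q_\alpha$ with $\E[Q_\alpha(\zeta_0)e^{z\cdot\zeta_0}]\equiv z^\alpha\E e^{z\cdot\zeta_0}$. The $\psi_\alpha$ are bounded, so for a large constant $J$ the function
\[1+\sum_{2\le|\alpha|\le\nu}J^{-|\alpha|}\psi_\alpha(x)Q_\alpha\]
is, for every $x$, a probability density with respect to the law of $\zeta_0$. Let $\lambda_x$ be the image of the resulting measure under multiplication by $J$. Then $\int e^{z\cdot y}\,d\lambda_x(y)\equiv\psi_z(x)\E e^{Jz\cdot\zeta_0}$. Multiplying \eqref{eq:eigen} by $\E e^{Jz\cdot\zeta_0}$ gives
\[\E e^{z\cdot(U+\zeta')-\tau\Lambda_L(z)}\equiv\E e^{z\cdot\zeta}.\]
The required bounds follow from $|U|\ll\tau$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
We run one construction with four choices of ingredients.
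\begin{center}
\begin{tabular}{c|l|l|c|l|l}
&assumption&$L$&$\nu$&coupling&$p_*$\\\hline
(A)&none&Brownian&2&Lemma~\ref{lem:exact}&$\min\{p,3\}$\\
(B)&$p>3$&third cumulant $\kappa$&3&Lemma~\ref{lem:exact}&$\min\{p,4\}$\\
(C)&$p>3$, $\kappa=0$&Brownian&3&Lemma~\ref{lem:smooth}&$p$\\
(D)&none&Brownian&2&Lemma~\ref{lem:smooth}&$p$
\end{tabular}
\end{center}
In each case $L_1$ has covariance $\mathrm{Id}$, so $\Lambda_L\equiv\Lambda$ by Lemma~\ref{lem:cumulants}.

To find $L$ in case (B), write $\kappa=\sum_iy_i^{\otimes3}$ as a finite sum. This is possible because cubes span the symmetric $3$-tensors and are closed under real scalar multiplication. Take compensated jumps $Jy_i$, each at rate $J^{-3}$. Their third cumulant is $\kappa$ and their covariance is $O(1/J)$. For large $J$, we can add a nondegenerate Brownian motion to make the total covariance $\mathrm{Id}$.

Fix a past $x^*$. We construct an orbit with law $\PP_{x^*}$, together with pairs $(\zeta^s,L^s)$ for $s=0,1,\dots$, so that
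\begin{equation}\label{eq:induction}
\text{given $\cF_s$, the pair $(\zeta^s,L^s)$ has law $\lambda_x\otimes\mathrm{Law}(L)$,}
\end{equation}
where $x$ is the past at time $\rho_s$. Here $\cF_s$ is still generated by the words alone.

Choose $(\zeta^0,L^0)$ according to \eqref{eq:induction}. If $s$ is not a renewal, set $(\zeta^{s+1},L^{s+1})=(\zeta^s,L^s)$. If $s$ is a renewal with past $x$, apply the chosen coupling to the two initial conditions of Lemma~\ref{lem:noise}. This gives a joint law for $(\zeta,L)$, $(w,\zeta',L')$ and the variables $\cT,G_m,E_m$; for Lemma~\ref{lem:exact} we put $G_m=E_m=0$. Using fresh randomness, sample from this law conditionally on $(\zeta,L)=(\zeta^s,L^s)$. Let $w$ be the word starting at time $s$, and set $(\zeta^{s+1},L^{s+1})=(\zeta',L')$. Only countably many pasts can occur, so no measurable selection is needed.

By \eqref{eq:induction}, the variables of this step have exactly the law of the chosen coupling, conditionally on $\cF_s$. Hence $w$ has the correct law and is independent of $\cF_s$, and \eqref{eq:induction} holds at time $s+1$. Denote the auxiliary variables of step $s$ by $\cT^s,G^s_m,E^s_m$, and set them to zero if $s$ is not a renewal. They satisfy the bounds of Section~\ref{sec:prob} uniformly in $s$. We will not need any independence between different steps.

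Define the hybrid paths
\[Y^s_i=R_s+\zeta^s+L^s_{(i-\rho_s)_+},\qquad i\ge s.\]
If $s$ is not a renewal, then $Y^{s+1}_i=Y^s_i$ for $i>s$. If $s$ is a renewal, then for $t\ge1$ the processes $Y^s_{s+t}-R_s$ and $Y^{s+1}_{s+t}-R_s$ are the coupled processes $Y_t$ and $Y'_t$.

We wish to estimate $D_i=R_i-L^0_i$. Let $a\ge0$ and a large $m$ be integers, and put $s=(a-m)_+$. For $a\le i\le a+m$ we have the telescoping identity
\[D_i=(R_i-Y^s_i)+\sum_{0\le j<s}(Y^{j+1}_i-Y^j_i)+\zeta^0.\]
Thus, unless $\cT^j>a-j$ for some $j<s$,
\begin{equation}\label{eq:key}
\max_{a\le i\le a+m}|D_i|\le C+\max_{i\le2m}\big(|R_{s+i}-R_s|+|L^s_i|\big)+\sum_{0\le j<s}\big(G^j_{a-j}+E^j_{a-j}\big).
\end{equation}
Note that the indices $a-j$ in the last sum are distinct and exceed $m$.

\begin{lemma}\label{lem:tight}
In cases \textup{(A)--(C)}, for every $q<p_*$, uniformly in $a,n\ge0$ and $y\ge1$,
\[\PP\Big(\max_{a\le i\le a+n}|D_i|>y\Big)\ll(n+y^2)y^{-q}.\]
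In case \textup{(C)} with exponential tails, also $\sup_a\PP(|D_a|>y)\ll e^{-cy}$.
\end{lemma}
\begin{proof}
We may assume that $y$ is large. Choose $\eps\in(0,1)$ with $(1-\eps/2)p_*\ge q$, and let $m=\lceil y^{2-\eps}\rceil$. By Lemma~\ref{lem:dev} with $b$ large, the maximum on the right of \eqref{eq:key} exceeds $y/4$ with probability $O(my^{-p})$. Since $p_*>2$, the exceptional event has probability
\[\ll\sum_{t>m}t^{-p_*/2}\ll m^{1-p_*/2}\le my^{-q}.\]
In cases (A) and (B), the sum in \eqref{eq:key} vanishes. In case (C), Minkowski's inequality and $p>3$ give
\begin{equation}\label{eq:sums}
\Big\|\sum_{j<s}G^j_{a-j}\Big\|_b\ll\sum_{t>m}\Big(\frac bt\Big)^{3/2}\ll\frac{b^{3/2}}{m^{1/2}},\qquad\E\sum_{j<s}E^j_{a-j}\ll m^{(3-p)/2}.
\end{equation}
Taking $b=p$, we see that the sum exceeds $y/2$ with probability $O(y^{-p}+m^{(3-p)/2}y^{-1})=O(my^{-q})$.

So in all three cases $\PP(\max_{a\le i\le a+m}|D_i|>y)\ll my^{-q}$. Covering $[a,a+n]$ by at most $1+n/m$ such windows proves the first claim.

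For exponential tails, the exceptional event has probability $O(e^{-cm})$, and the sum of the $E^j_{a-j}$ has mean $O(e^{-cm})$. By \eqref{eq:sums} with $b=m$, the sum of the $G^j_{a-j}$ exceeds $Cm$ with probability at most $e^{-m}$. Together with Lemma~\ref{lem:dev}, this gives $\PP(|D_a|>Cm)\ll e^{-cm}$.
\end{proof}

It remains to make the coupling stationary. The argument is in the spirit of the fact that tight cocycles are coboundaries \cite{Sch}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider any of the cases (A)--(C). Let $o_i\in\widehat\Delta$ be the position of the orbit at time $i$, and put
\[\Theta_i=(o_i,\ L^0_{i+1}-L^0_i,\ D_i)\in\widehat\Delta\times\R^d\times\R^d,\]
with $\Theta_i=\Theta_0$ for $i<0$. Give the set of words the discrete topology. Then $\widehat\Delta$ is a Polish space on which $f$ and $\hat v$ are continuous. By the law of large numbers applied to cylinder sets, the Ces\`aro averages of the laws of $o_i$ converge weakly to the invariant measure. The laws of the $D_i$ are tight, by Lemma~\ref{lem:tight} with $q>2$. Hence the measures
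\[\frac1N\sum_{a<N}\mathrm{Law}\big((\Theta_{a+i})_{i\in\Z}\big)\]
are tight on $\widetilde M=(\widehat\Delta\times\R^d\times\R^d)^\Z$. Let $\widetilde\mu$ be a limit point. It is invariant under the shift $\tT$.

Write $(o,Z,D)$ for the coordinate at time $0$. Under $\widetilde\mu$, the point $o$ has the invariant law, and the $Z\circ\tT^i$ are iid copies of $L_1$. The relations
\[o\circ\tT=f(o),\qquad D\circ\tT-D=\hat v(o)-Z\]
define a closed set, so they hold $\widetilde\mu$-almost surely. By Lemma~\ref{lem:model},
\[v(o)=Z+\chi\circ\tT-\chi,\qquad\text{where }\chi=D+g(o).\]
The events in Lemma~\ref{lem:tight} are open, so its bounds pass to $\widetilde\mu$. Moreover, $\max_{k\le n}|g\circ f^k|\ll1+\rho_0+\max_{k<n}\tau_k$, and this exceeds $y$ with probability $O((n+y)y^{-p})$. For exponential tails, $g$ has an exponential moment. So \eqref{eq:tail} holds for all $q<p_*$. Case (A) proves (i), and case (C) proves (ii) and (iii).
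\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose that $\Sigma=\Sigma'$. The extensions given by Theorem~\ref{thm:main} for $v$ and $v'$ have the same iid Gaussian shift as a factor. On their relatively independent joining over this factor we have $Z=Z'$. So $v-v'$ is the coboundary of $\chi-\chi'$.

If also $p>3$ and $\kappa=\kappa'$, use case (B) of the preceding proof, with the same $L$ for both observables. Since $p_*>3$, the bound \eqref{eq:tail} gives $\chi,\chi'\in L^1$. We conclude in the same way.

Conversely, if $v$ and $v'$ are cohomologous in an extension, then $(S_n-S'_n)/\sqrt n\to0$ in probability. The central limit theorem, which follows from \eqref{eq:main}, gives $\Sigma=\Sigma'$. If $p>3$ and the transfer function is integrable, then \eqref{eq:invariant} and \eqref{eq:edgeworth} give $\kappa(\xi)=\kappa'(\xi)$ for all $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
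Write $B_n=\sum_{i<n}Z\circ\tT^i$.

(i) We have $\E\sin(\xi\cdot B_n/\sqrt n)=0$. If $\chi\in L^1$, then \eqref{eq:invariant} and \eqref{eq:edgeworth} force $\kappa=0$.

(ii) Take $M=\Delta$ with $\PP(h>j)\sim cj^{-\beta}$. Let $\bar h=\E h$ and $v=1-\bar h1_{\mathrm{base}}$. Fix $\eps\in(0,1)$. For large $y$, put $m=[y^{2-\eps}]$ and $k=[(m-3y)/\bar h]$. If the first $k$ complete columns have total height at least $m$, then the base is visited at most $k$ times before time $m$, so $S_m\ge3y$.

This happens if exactly one of these $k$ heights exceeds $5y$ and the others sum to at least $(k-1)\bar h-y$. Since $k=o(y^2)$, Chebyshev's inequality shows that the latter event has probability at least $cky^{-\beta}$. From $|S_m|\le|B_m|+|\chi|+|\chi\circ\tT^m|$ we deduce
\[2\widetilde\mu(|\chi|\ge y)\ge cy^{2-\eps-\beta}-Ce^{-cy^\eps}.\]
As $\eps$ is arbitrary, $\chi\notin L^r$ for $r>\beta-2$.

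(iii) The event $|B_n|\ge(\sup|v|+2)n$ has probability at least $e^{-Cn}$. On it, $|\chi|+|\chi\circ\tT^n|\ge2n$. Hence $2\widetilde\mu(|\chi|\ge n)\ge e^{-Cn}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
We take $W(t)=n^{-1/2}B_{nt}$. In every $L^r$ we have $B_t-B_{[t]}=O(1)$ and $\sup_{t\le n}|B_t-B_{[t]}|=O(\sqrt{\log n})$. So (ii) and (iii) follow from \eqref{eq:intro} and the corresponding parts of Theorem~\ref{thm:main}.

For (i) we use case (D). Let $2<q<p$. We claim that
\begin{equation}\label{eq:D}
\PP\Big(\max_{i\le n}|D_i|>y\Big)\ll ny^{-q}\qquad\text{for all }n,y\ge1.
\end{equation}
We may assume that $y$ is large and that $y\ge n^{1/p}$. Choose $m$ as in the proof of Lemma~\ref{lem:tight}. If $n\le m$, apply Lemma~\ref{lem:dev} to $R$ and to $L^0$. Otherwise, apply \eqref{eq:key} for all multiples $a\le n$ of $m$. The terms are controlled as follows.
\begin{itemize}
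\item Some $\cT^j$ with $j<n$ exceeds $m$ with probability $O(nm^{-p})$.
\item One of the maxima on the right of \eqref{eq:key} exceeds $y/4$ with probability $O(ny^{-p})$.
\item Each sum of the $E^j_{a-j}$ is at most $\sum_{j<n}E^j_m$, which exceeds $y/4$ with probability $O(nm^{(1-p)/2}y^{-1})$.
\item Each sum of the $G^j_{a-j}$ has $L^p$ norm $O(\log n)=O(\log y)$. So one of them exceeds $y/4$ with probability $O(ny^{-p}\log^py)$.
\end{itemize}
All four probabilities are $O(ny^{-q})$, which proves \eqref{eq:D}.

Finally, we pass from $\PP_{x^*}$ to the invariant measure. The words starting at times $t_0,t_1,\dots$ are iid and independent of $\cF_0$. Generate them, together with $L^0$, by the construction above, independently of $\cF_0$. Let $B$ run as an independent Brownian motion until time $t_0$ and then follow the increments of $L^0$. Then $B$ is a Brownian motion. Replacing $x^*$ by the true past changes every partial sum of $U$ by at most $C\sum_k\vartheta^k\tau_k$. Hence
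\[\max_{i\le n}|S_i-B_i|\le\max_{i\le n}|D_i|+C\sum_{k\ge0}\vartheta^k\tau_k+\max_{i\le n}|\delta_i|+\sup_{t\le\min\{t_0,n\}}|B_t|.\]
By \eqref{eq:delta} and $t_0\in L^{p-1}$, the last three terms have $L^p$ norm $O(n^{1/p})$. So \eqref{eq:D} holds with $S_i-B_i$ in place of $D_i$. Integrating in $y$ gives $\|\max_{i\le n}|S_i-B_i|\|_r\ll n^{1/q}$ for $r<q$. Since $q<p$ is arbitrary, this proves the Wasserstein bound. The almost sure bound follows from the Borel--Cantelli lemma along powers of two.
\end{proof}

\end{document}
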